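\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\arccot}{\operatorname{arccot}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\D}{{\mathbf D}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\I}{\sqrt{-1}}

\numberwithin{equation}{section}
\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
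 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
 \newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
 \newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Tensor products of Bridgeland semi-stable objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a tensor product theorem for Li's Bridgeland stability conditions
on smooth complex projective varieties of any dimension.
It is a special case of a bound governed by Horn's inequalities.
\end{abstract}

\maketitle

\section{Introduction}

Let $\iota:X \hookrightarrow \PP^n$ be a smooth projective variety over $\CC$
and $H$ the hyperplane class.
For $z=b+\I a$ with $a \gg 0$, Li \cite{Li2} (see also \cite{LLLMPSZ})
constructed a Bridgeland stability condition $\sigma_z=(Z_z,\cP_z)$ on $X$ with
$$
Z_z(E)=-\int_{\PP^n} e^{-zH}\ch(\iota_*E).
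$$
If $X=\PP^n$, then every $a>0$ is allowed, and on $\PP^2$ these are
the stability conditions of Arcara and Bertram \cite{AB}.
For a semi-stable object $E$ of phase in $(0,1)$, we set
$$
\mu_z(E):=b-a\frac{\re Z_z(E)}{\im Z_z(E)},
$$
which is the usual slope if $X=\PP^1$.
For $E \in \cP_z(>0)$, let $\mu_z^-(E)$ be the slope of the last
Harder-Narasimhan factor, or $+\infty$ if $E \in \cP_z(\geq 1)$.

For slope stability of vector bundles in characteristic 0, one has
$\mu_{\min}(E \otimes F)=\mu_{\min}(E)+\mu_{\min}(F)$
(\cite{NS}, \cite{Ha}, \cite{Mar}, \cite{RR}).
This tensor product theorem is a basic tool for the Bogomolov inequality
and for the positivity of vector bundles.
As far as we know, the problem of finding its counterpart for Bridgeland
stability has been open even on $\PP^2$.
The classical proofs use Hermite-Einstein metrics, the Frobenius map,
or the fact that a destabilizing subsheaf is determined by its generic fiber,
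and they do not apply to subobjects in a tilted category.
The known results treat special factors or coarser invariants.
The effect of a line bundle on the phases is studied in \cite{Li1}, \cite{Li2},
and that of certain vector bundles on tilt slopes in \cite[sect. 4.4]{LLPZ}.
Stability conditions on the product with a curve are constructed
in \cite{Liu}.
Eisenbud and Schreyer \cite{ES} bound the regularity indices of a tensor
product on $\PP^n$, and Pareschi and Popa \cite{PP} show that tensor products
preserve vanishing on an abelian variety.

In this paper, we shall prove such a theorem in every dimension.
The parameters of the stability conditions have to be added as well as
the slopes: for all $E \in \cP_z(>0)$ and $F \in \cP_w(>0)$, we have
$E \otimes^{\mathbf L} F \in \cP_{z+w}(>0)$ and
\begin{equation}\label{eq:intro}
\mu_{z+w}^-(E \otimes^{\mathbf L} F) \geq \mu_z^-(E)+\mu_w^-(F)
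\end{equation}
(Corollary \ref{cor:slope}).
This is a special case of a more general result.
To a parameter $z$ and a phase $\phi \in (0,1)$, we attach the $n$ real numbers
$t$ for which a line bundle of degree $t$ on $\PP^n$ would have phase $\phi$
modulo $\ZZ$.
We shall show that
\begin{equation}\label{eq:intro2}
\cP_{z_1}(\geq \phi_1) \otimes^{\mathbf L} \cP_{z_2}(\geq \phi_2)
\subset \cP_z(\geq \phi)
\end{equation}
whenever the three $n$-tuples are the eigenvalues of symmetric matrices
$A_1,A_2,A$ with $A_1+A_2 \geq A$, that is, whenever they satisfy Horn's
inequalities (Theorem \ref{thm:main}).
On $\PP^2$, these inequalities are also necessary for \eqref{eq:intro2} to
hold at all scales (Proposition \ref{prop:necessary}).
We do not know whether this is so for $n \geq 3$.
As applications, we get a vanishing theorem for tensor products and an
extension of Hartshorne's ampleness criterion \cite{Ha}
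(Corollaries \ref{cor:vanishing} and \ref{cor:ample}).

The matrices appear in the following way.
An abelian variety isogenous to the $n$-th power of an elliptic curve has
stability conditions parameterized by the Siegel upper half space.
Near a real symmetric matrix on the boundary, stability is controlled by the
vanishing of cohomology groups, and tensor products can be treated
as in \cite{PP}.
So we have to move from a scalar matrix to the boundary without crossing a wall.
On a surface, semi-stability is constant along a connected set on which the real
line spanned by the central charge imposes a fixed linear condition on
classes. This is used by Maciocia \cite{Mac} and Yoshioka \cite[sect. 4]{Y},
and a general form is given in \cite{Li1}.
In our situation the analogous condition holds only for classes which are
polynomials in the polarization.
We get around this by choosing the abelian variety so close to a very general
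one that all other classes are too large to define a wall.

The paper is arranged as follows.
In section \ref{sect:back}, we recall the known results which we use.
In section \ref{sect:tori}, we construct the family over the Siegel upper half
space and study tensor products near its boundary.
In section \ref{sect:walls}, we study walls on a general torus, and show that
semi-stable objects on $\PP^n$ stay almost semi-stable after a pull-back to
such a torus.
In section \ref{sect:tensor}, we prove the main result and give its consequences.
The appendix contains a lemma on resolutions and some examples.

\section{Background material}\label{sect:back}

\subsection{Basic notation}

We work over $\CC$. All functors, including $\otimes$, are derived from now on.
$\D(X)$ is the bounded derived category of $X$, and $\D^{\leq d}(X)$
consists of the complexes with no cohomology sheaf in degree $>d$.
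A stability condition $\sigma=(Z,\cP)$ is always assumed to satisfy the support
property with respect to some quotient of the numerical Grothendieck group.
$\phi^+(E)$ and $\phi^-(E)$ denote the largest and the smallest phase of the
Harder-Narasimhan factors of $E$, and
$$
d(\cP,\cP'):=\sup_{E \ne 0}\max_{\pm}|\phi^\pm_{\cP}(E)-\phi^\pm_{\cP'}(E)|.
$$
We use Bridgeland's deformation theorem \cite{Br}, and the fact that the constant
in the support property can be chosen uniformly on a compact set of stability
conditions (cf. \cite[Lem. 6.2]{Br}).

$\HH$ is the upper half plane, and $\HH_n$ is the set of complex symmetric
$n \times n$ matrices $W$ with $\im W>0$.
Inequalities between real symmetric matrices are those of quadratic forms,
and a number is identified with a scalar matrix.
The function $\arccot$ takes values in $(0,\pi)$.

\subsection{Stability conditions on abelian varieties}

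\begin{thm}\label{thm:abelian}
Let $\sigma$ be a stability condition on an abelian variety $T$.
\begin{enumerate}
\item[(1)] \cite[Thm. 3.5.1]{Po}
$\sigma$ is invariant under translations and under $\Pic^0(T)$.
\item[(2)] \cite[Thm. 1.1, Cor. 2.16]{FLZ}
The structure sheaves of points are stable of the same phase, and
line bundles are stable.
\item[(3)] \cite[Thm. 1.1]{LMPSZ}
If $T$ is a product of elliptic curves, then $\sigma$ is determined by
its central charge and the phase of points.
\end{enumerate}
\end{thm}

In (3) we need not specify the lattice, since the support property passes to the
quotient lattice $Z(K(T)) \subset \CC$.

\begin{thm}[{\cite[Cor. 2.2.2]{Po}, \cite[Prop. 3.4]{Li2}}]\label{thm:induce}
Let $f:X' \to X$ be a finite morphism of smooth projective varieties.
\begin{enumerate}
\item[(1)]
Let $(Z,\cP)$ be a stability condition on $X$ with
$f_*\cO_{X'} \otimes \cP(\phi) \subset \cP(\geq \phi)$ for all $\phi$.
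Then $Z \circ f_*$ and $\{E \mid f_*E \in \cP(\phi)\}$ form a stability
condition on $X'$.
\item[(2)]
Assume that $f$ is surjective.
Let $(Z',\cP')$ be a stability condition on $X'$ with
$f^*f_*\cP'(\phi) \subset \cP'(\leq \phi)$ for all $\phi$.
Then $Z' \circ f^*$ and $\{E \mid f^*E \in \cP'(\phi)\}$ form a stability
condition on $X$.
\end{enumerate}
\end{thm}

\begin{lem}[{cf. \cite[Lem. 5.3]{Li2}}]\label{lem:isogeny}
Let $\gamma:T' \to T$ be an isogeny.
There is a bijection between stability conditions $(Z,\cP)$ on $T$ and
$(Z',\cP')$ on $T'$ such that $Z=Z' \circ \gamma^*$,
$\gamma^*\cP(\phi) \subset \cP'(\phi)$ and
$\gamma_*\cP'(\phi) \subset \cP(\phi)$.
\end{lem}

\begin{proof}
$\gamma_*\gamma^*E$ is a sum of twists of $E$ by elements of $\Pic^0(T)$, and
$\gamma^*\gamma_*E'$ is a sum of translates of $E'$.
By Theorem \ref{thm:abelian} (1), both parts of Theorem \ref{thm:induce} apply.
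After dividing the central charge in (1) by $\deg \gamma$, they give
mutually inverse maps with the stated properties.
\end{proof}

In particular, Theorem \ref{thm:abelian} (3) holds for every abelian variety
isogenous to a product of elliptic curves. We refer to this as the
{\it uniqueness}.

\subsection{Li's stability conditions}

We fix an elliptic curve $C=\CC/(\ZZ+\tau\ZZ)$, $\tau \in \HH$, and set $Y:=C^n$.
Let $h_j$ be the class of a fiber of the $j$-th projection.
We set $\Theta:=\sum_j h_j$ and $h_J:=\prod_{j \in J}h_j$ for
$J \subset \{1,\dots,n\}$.

\begin{thm}[{\cite{Liu}, \cite[Thm. 4.5]{LMPSZ}}]\label{thm:Liu}
There is a stability condition on $Y$ with central charge
$-\int_Y e^{-\I\Theta}\ch(E)$ such that points have phase $1$ and the support
property holds with respect to the numbers $\int_Y h_J\ch(E)$.
\end{thm}

More generally, for each $z \in \HH$ there is a unique stability condition
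$\sigma_z=(Z_z,\cP_z)$ on $Y$ with $Z_z(E)=-\int_Y e^{-z\Theta}\ch(E)$
and points of phase 1 (\cite{LLLMPSZ}, or Proposition \ref{prop:family} below).
Let $q:Y \to \PP^n$ be the quotient by $(\ZZ/2\ZZ)^n \rtimes {\mathfrak S}_n$.
Then $q^*H=2\Theta$.

\begin{thm}[{\cite[Thm. 6.3]{Li2}, \cite[Thm. 5.6]{LLLMPSZ}}]\label{thm:Li}
For $z \in \HH$,
$$
Z_z(E):=-\int_{\PP^n}e^{-zH}\ch(E),\quad
\cP_z(\phi):=\{E \in \D(\PP^n) \mid q^*E \in \cP_{2z}(\phi)\}
$$
define a stability condition $\sigma_z$ on $\PP^n$.
\end{thm}

Points of $\PP^n$ are semi-stable of phase 1. Since a complex maps non-trivially
to a point in its top degree, we have
$\cP_z(>0) \subset \D^{\leq 0}(\PP^n)$.

\begin{defn}
Let $\iota:X \hookrightarrow \PP^n$ be a smooth subvariety.
$z \in \HH$ is {\it admissible} for $X$, if
$\iota_*\cO_X \otimes \cP_z(\phi) \subset \cP_z(\geq \phi)$ for all $\phi$.
In this case, $\sigma_z=(Z_z,\cP_z)$ also denotes the stability condition on
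$X$ given by Theorem \ref{thm:induce} (1).
\end{defn}

Every $z$ is admissible for $\PP^n$. In general $z$ is admissible if
$\im z \gg 0$ (\cite[Thm. 6.5]{Li2}, or Lemma \ref{lem:admissible} below).

\section{Stability conditions on tori isogenous to $C^n$}\label{sect:tori}

\subsection{A family over the Siegel upper half space}

We write $Y=V/\Gamma_0$, where $V=\CC^n$ and $\Gamma_0=(\ZZ+\tau\ZZ)^n$.
Let $\cT$ be the set of tori $V/\Gamma$ such that $\Gamma$ is commensurable with
$\Gamma_0$.
A {\it cover} is a natural map $\gamma:V/\Gamma' \to V/\Gamma$,
$\Gamma' \subset \Gamma$.
We regard a cohomology class of $T \in \cT$ as a constant form on $V$,
and hence as a class on $Y$.
Then $\ch(\gamma^*E)=\ch(E)$ and $\ch(\gamma_*E)=\deg \gamma \cdot \ch(E)$.
Let $\|\cdot\|$ be the norm on forms defined by the flat metric $\Theta$.
For a complex symmetric matrix $W$, we set
$$
[W]:=\frac{\I}{2\im \tau}\sum_{j,k}W_{jk}\,dx_j \wedge d\bar{x}_k.
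$$
Then $[1]=\Theta$ and $\int_Y e^{[W]}=\det W$.
If $B$ is a rational symmetric matrix, then $[B]$ is the class of a line bundle
on a cover of any $T \in \cT$.

Let $\Lambda$ be the ring of rational Hodge classes on $Y$.
It is generated by divisors by a theorem of Tate and Murasaki
(see \cite[sect. 3]{Go}), and the intersection pairing on it is non-degenerate by the
Hodge-Riemann relations.
Let $\cS$ be the manifold of stability conditions on $Y$ satisfying
$\|\ch(E)\| \leq c|Z(E)|$ for some $c$ and all semi-stable objects $E$.
By Lemma \ref{lem:isogeny}, a point of $\cS$ defines a stability condition on
every $T \in \cT$, compatibly with covers.
The central charge $\Lambda \to \CC$, the constant $c$, and the distance between
two slicings do not depend on $T$.

Stability conditions with the full support property are constructed in much
greater generality in \cite{Ch} and \cite{GRRZ}.
We need the following explicit family. As in \cite[Thm. 4.5]{LMPSZ},
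its support property comes from the uniqueness.

\begin{prop}\label{prop:family}
There is a continuous map $\HH_n \to \cS$, $W \mapsto \sigma_W=(Z_W,\cP_W)$,
such that points have phase $1$ and
$$
Z_W(E)=-\int_Y e^{-[W]}\ch(E).
$$
\end{prop}

\begin{proof}
We first show that the stability condition $\sigma=(Z,\cP)$ of
Theorem \ref{thm:Liu} belongs to $\cS$.
We set $K:=\End(C) \otimes \QQ \subset \CC$, and let $\overline{K}$ be its
closure, which is $\RR$ or $\CC$.
An element $g \in \GL_n(K)$ gives isomorphisms $V/\Gamma \to V/g\Gamma$, so it
acts on stability conditions by Lemma \ref{lem:isogeny}.
If $g$ is unitary, then it preserves $\Theta$ and $\int_Y$, and hence fixes
$\sigma$ by the uniqueness. Therefore
$$
\left|\int_Y g^*h_J \cdot \ch(E)\right| \leq c_g|Z(E)|
$$
for all semi-stable $E$ and all $J$.
It is sufficient to show that these classes $g^*h_J$ span $\Lambda_\RR$.
For a linear form $l$ on $V$ with coefficients in $\overline{K}$, we set
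$h_l:=\frac{\I}{2\im \tau}dl \wedge d\bar{l}$. These classes span $\NS(Y)_\RR$.
A product $h_{l_1}\cdots h_{l_s}$ vanishes if the $l_j$ are linearly dependent.
Otherwise it depends, up to a scalar, only on their span. So it is a multiple of
$g^*h_J$ for a unitary $g \in \GL_n(\overline{K})$.
Such a $g$ is a limit of unitary elements of $\GL_n(K)$.
Since $\Lambda$ is generated by divisors, we get $\sigma \in \cS$.

By the deformation theorem, $\sigma_W$ exists for $W$ in a connected
neighborhood $U$ of $\I \in \HH_n$.
Points remain of phase 1, since they are stable and their central charge
is negative.
Let $g \in \GL_n(\QQ)$ and let $B$ be a rational symmetric matrix.
We pull back $\sigma_W$ by $g$, twist it by a line bundle of class $[B]$ on a
cover, and multiply the central charge by $(\det g)^2$.
The result has central charge $Z_{{}^t\!gWg+B}$.
The maps $W \mapsto {}^t\!gWg+B$ are dense in a group which acts transitively on
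$\HH_n$, so the images of $U$ cover $\HH_n$.
The resulting families agree on the overlaps by the uniqueness.
\end{proof}

\begin{lem}\label{lem:basic}
Let $T \in \cT$, and let $L$ be a line bundle on $T$ with $c_1(L)=[B]$ for a rational
symmetric matrix $B$.
\begin{enumerate}
\item[(1)] $\cP_W(\phi) \otimes L=\cP_{W+B}(\phi)$.
\item[(2)] $d(\cP_z,\cP_{z'})=d(\cP_{az+b},\cP_{az'+b})$ for
$z,z' \in \HH$, $a>0$ and $b \in \RR$.
\item[(3)] $E \in \cP_W(\phi)$ if and only if
$E^\vee[n] \in \cP_{-\overline{W}}(2-\phi)$.
\item[(4)] The $\sigma_W$-phase of $L$ is $1-\frac{1}{\pi}\sum_j \arccot e_j$,
where $e_1,\dots,e_n$ are the eigenvalues of $(\im W)^{-1}(B-\re W)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) and (3) follow from the uniqueness. For (3), we note that $Z_{-\overline{W}}(E^\vee[n])$
is the complex conjugate of $Z_W(E)$.
If $\sqrt{a}$ and $b$ are rational, then (2) follows from the last part of the
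preceding proof. The general case follows by continuity.

(4) We have $Z_W(L)=-\det(\im W)\prod_j(e_j-\I)$.
Since $L$ is always stable, the formula holds up to an even integer which is
independent of $W$.
The phase lies in $[1-n,1]$, since $\Hom(L,\cO_x) \ne 0$ and
$\Hom(\cO_x,L[n]) \ne 0$.
As $W$ varies, the formula takes all values in $(1-n,1)$. Hence the integer is 0.
\end{proof}

\begin{lem}\label{lem:admissible}
There is a number $a_0$, depending only on $n$, $C$ and the Hilbert polynomial of
$X \subset \PP^n$, such that $z$ is admissible for $X$ if $\im z \geq a_0$.
\end{lem}

\begin{proof}
The Hilbert polynomial bounds the regularity of the ideal of $X$.
Hence $\iota_*\cO_X$ has a finite resolution by $\cO_{\PP^n}$ in degree 0 and
sums of $\cO_{\PP^n}(-e)$, $0 \leq e \leq e_0$, in negative degrees,
where $e_0$ depends only on $n$ and this polynomial.
If $G \in \cP_z(\phi)$, then $G(-e) \in \cP_{z-e}(\phi)$.
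By Lemma \ref{lem:basic} (2) and continuity, $d(\cP_z,\cP_{z-e})<1$ for
$\im z \gg e_0$.
Then $G(-e)[j] \in \cP_z(\geq \phi)$ for $j \geq 1$, which implies the claim.
\end{proof}

\subsection{Tensor products near the boundary}

The following is a form of the preservation of vanishing in \cite{PP}.

\begin{prop}\label{prop:boundary}
Assume that $W_1,\dots,W_m,W \in \HH_n$ satisfy
\begin{equation}\label{eq:boundary}
\sum_{k=1}^m(\re W_k-n\im W_k)>\re W+n\im W.
\end{equation}
Let $E_k \in \cP_{W_k}(\geq \frac12)$ and $Q \in \cP_W(\leq \frac12)$ be objects on
$T \in \cT$. Then $\Hom(E_1 \otimes \cdots \otimes E_m,Q)=0$.
\end{prop}

\begin{proof}
We take $d \geq 1$ such that $Q$ has no cohomology sheaf in degree $\leq -d$.
We choose rational symmetric matrices $B_k \leq \re W_k-n\im W_k$ and a rational
number $\delta>0$ with
\begin{equation}\label{eq:delta}
\sum_k(B_k-d(n+1)\delta) \geq \re W+n\im W.
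\end{equation}
Since $Q$ is a direct summand of $\gamma_*\gamma^*Q$, we may replace $T$ by a cover.
So we may assume that there are line bundles $L_k$ with $c_1(L_k)=[B_k]$ and a very
ample line bundle $N$ with $c_1(N)=\delta\Theta$.

Let $L$ be a line bundle with $c_1(L)=[B]$, $B \leq B_k$.
For $\sigma_{W_k}$, the numbers $e_j$ of Lemma \ref{lem:basic} (4) are at most $-n$.
Since $\arccot n<1/n$, the phase of $L[n-1]$ is less than $1/\pi$.
Hence
$$
H^i(E_k \otimes L^{-1})=\Hom(E_k,L[n-i])^\vee=0,\quad i>0.
$$
Thus Lemma \ref{lem:resolution} applies to $E_k \otimes L_k^{-1} \otimes N^n$.
It shows that $E_k$ lies in $\D^{\leq 0}(T)$ and in the extension closure of
$\D^{\leq -d}(T)$ and the objects $L_k \otimes N^{-n-l(n+1)}[l]$, $0 \leq l<d$.

By \eqref{eq:delta}, $E_1 \otimes \cdots \otimes E_m$ lies in the extension closure
of $\D^{\leq -d}(T)$ and objects $L[l]$, where $l \geq 0$ and $c_1(L)=[B]$ with
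$B \geq \re W+n\im W$.
By Lemma \ref{lem:basic} (4) again, the $\sigma_W$-phase of such an $L$ is greater
than $1-1/\pi>1/2$.
Therefore none of these objects has a non-zero morphism to $Q$.
\end{proof}

\section{Walls on a general torus}\label{sect:walls}

\subsection{Paths to the boundary}

\begin{defn}
Let $M>0$. $T \in \cT$ is {\it $M$-general}, if $\Theta$ is a principal
polarization on $T$ and every $E \in \D(T)$ with $\|\ch(E)\| \leq M$ satisfies
$\ch(E) \in \QQ[\Theta]$.
\end{defn}

Let ${\mathcal A}$ be the quotient of $\HH_n$ by the principal congruence subgroup of
level 3. It is a smooth irreducible quasi-projective variety with a universal
family of principally polarized abelian varieties.

\begin{lem}\label{lem:general}
Every non-empty Zariski open subset of ${\mathcal A}$ contains a point whose
polarized abelian variety is isomorphic to $(T,\Theta)$ for an $M$-general $T$.
\end{lem}

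\begin{proof}
Over $\HH_n$, the integral cohomology of the fibers $T_\Omega$ and the class
$\Theta$ of the polarization are constant, and the norm defined by the flat metric
$\Theta$ varies continuously.
By Mattuck's theorem \cite{Mat} (see also \cite[sect. 17.4]{BL}), there is $\Omega_0$ such
that the ring of Hodge classes of $T_{\Omega_0}$ is $\QQ[\Theta]$.
There are finitely many classes in
$\frac{1}{n!}H^*(T_{\Omega_0},\ZZ) \setminus \QQ[\Theta]$ of norm at most $2M$.
None of them is a sum of $(p,p)$-classes at $\Omega_0$, and this is an open condition.
Hence there is a neighborhood $U$ of $\Omega_0$ such that, for $\Omega \in U$, every Chern
character on $T_\Omega$ of norm at most $M$ lies in $\QQ[\Theta]$.

The inverse image of the given Zariski open set is open and dense in $\HH_n$,
and the orbit $\Sp_{2n}(\QQ) \cdot \tau$ is dense.
So they have a common point $\Omega \in U$.
The polarized rational Hodge structure of $T_\Omega$ is isomorphic to that of $Y$.
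Hence $(T_\Omega,\Theta) \cong (T,\Theta)$ for some $T \in \cT$, and $T$ is $M$-general.
\end{proof}

For $z=b+\I a \in \HH$ and $\phi \in (0,1)$, we set
\begin{equation}\label{eq:lambda}
\lambda_j(z,\phi):=b+a\cot\frac{(j-\phi)\pi}{n},\quad 1 \leq j \leq n.
\end{equation}
Then $\lambda_1>\cdots>\lambda_n$, and each $\lambda_j$ is a strictly increasing function of
$\phi$.
By Lemma \ref{lem:basic} (4), line bundles on $\PP^n$ are semi-stable and
\begin{equation}\label{eq:line-bundle}
\cO_{\PP^n}(t)[j-1] \in \cP_z(\geq \phi) \iff t \geq \lambda_j(z,\phi).
\end{equation}

\begin{defn}
A real symmetric $n \times n$ matrix is {\it of type $(z,\phi)$}, if its eigenvalues are
$\lambda_1(z,\phi),\dots,\lambda_n(z,\phi)$.
\end{defn}

\begin{prop}\label{prop:path}
Let $A$ be a matrix of type $(z,\phi)$, and $U$ a neighborhood of $A$ in the space of
complex symmetric matrices. Let $\epsilon,R>0$.
Then there are $W \in U \cap \HH_n$ and $M>0$ with the following property.
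Let $T$ be $M$-general, and let $E \in \cP_z(\psi)$ be an object on $T$ with
$|Z_z(E)| \leq R$. Then
\begin{enumerate}
\item[(1)] $E \in \cP_W(\geq \frac12)$ if $\psi \geq \phi+\epsilon$,
\item[(2)] $E \in \cP_W(\leq \frac12)$ if $\psi \leq \phi-\epsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $\phi \pm \epsilon \in (0,1)$.
We set $\theta:=\pi(1-\phi)$, $\lambda_j:=\lambda_j(z,\phi)$ and
$\zeta_j:=(\lambda_j-z)/(\lambda_j-\bar{z})$.
The $\zeta_j$ are the $n$-th roots of $e^{-2\I\theta}$.
For $0 \leq t \leq 1$, we define $z_j(t)$ by
$$
\frac{z_j(t)-z}{z_j(t)-\bar{z}}=t\zeta_j.
$$
Let $W_t$ be the matrix with the same eigenvectors as $A$ and eigenvalues $z_j(t)$.
Then $W_0=z$, $W_1=A$, and $W_t \in \HH_n$ for $t<1$.
With $\kappa_t:=t^ne^{-2\I\theta}$, we have
$$
\det(x-W_t)=\frac{(x-z)^n-\kappa_t(x-\bar{z})^n}{1-\kappa_t}.
$$
The classes $e^{x\Theta}$ $(x \in \RR)$ span $\RR[\Theta]$, and
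$Z_W(e^{x\Theta})=-\det(x-W)$. Hence
\begin{equation}\label{eq:g_t}
Z_{W_t}=g_t \circ Z_z \text{ on $\RR[\Theta]$, where }
g_t(\xi):=\frac{\xi-\kappa_t\bar{\xi}}{1-\kappa_t}.
\end{equation}
For $t<1$, $g_t$ is an orientation preserving $\RR$-linear automorphism of $\CC$
which is the identity on $\RR$.
Let $f_t:\RR \to \RR$ be the induced increasing map on phases, with $f_t(0)=0$ and $f_t(1)=1$.
Since
$$
g_1(e^{\I\pi\psi})=\frac{\sin \pi(\phi-\psi)}{\sin \theta},
$$
we have $f_t(\phi+\epsilon) \to 1$ and $f_t(\phi-\epsilon) \to 0$ as $t \to 1$.
We fix $r<1$ such that $W:=W_r \in U$ and
$f_r(\phi-\epsilon) \leq \frac12 \leq f_r(\phi+\epsilon)$.

For $0 \leq t \leq r$, we set $Z'_t:=g_t^{-1} \circ Z_{W_t}$ and
$\cP'_t(\psi):=\cP_{W_t}(f_t(\psi))$.
This is a path in $\cS$ starting at $\sigma_z$, and $Z'_t=Z_z$ on $\RR[\Theta]$ by
\eqref{eq:g_t}.
There is $c>0$, independent of $t$ and $T$, such that $\|\ch(F)\| \leq c|Z'_t(F)|$ for
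all $\cP'_t$-semi-stable objects $F$. We set $M:=2cR$.

Let $T$ and $E$ be as in the statement.
It is sufficient to prove that
$$
\Sigma:=\{t \in [0,r] \mid E \in \cP'_t(\psi)\}
$$
is the whole interval.
It is closed and contains 0, so we shall show that it is open.
Since $\|\ch(E)\| \leq M$, we have $Z'_t(E)=Z_z(E)$ for all $t$.
Let $s \in \Sigma$ and assume that $d(\cP'_s,\cP'_t)<\frac18$.
Let $E_1 \to E \to E_2$ be the triangle in which $E_1$ is the first
Harder-Narasimhan factor of $E$ for $\cP'_t$.
All $\cP'_t$-phases of $E$ are within $\frac18$ of $\psi$, so
$$
|Z'_t(E_1)| \leq \frac{|Z'_t(E)|}{\cos(\pi/8)} \leq 2R.
$$
Hence $\ch(E_1) \in \QQ[\Theta]$ and $Z'_t(E_1)=Z'_s(E_1)$.
On the other hand, $E_1$ and $E_2$ belong to
$\cP'_s((\psi-\frac14,\psi+\frac14))$.
Thus $E_1$ is a subobject of the semi-stable object $E$ in the heart
$\cP'_s((\psi-\frac12,\psi+\frac12])$, and the phase of $Z'_s(E_1)$ is at most $\psi$.
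So all $\cP'_t$-phases of $E$ lie in $(\psi-\frac18,\psi]$.
Since $Z'_t(E)$ has phase $\psi$, we get $t \in \Sigma$.
\end{proof}

\subsection{Pull-backs from the projective space}

$Y$ is not $M$-general for large $M$ if $n \geq 2$, so we shall deform the map
$q:Y \to \PP^n$.
In order to control the phases when the abelian variety moves, we embed it in a
fixed projective space. We set $N:=4^n-1$, and denote the multiplication by $m$ by $m_T$.

\begin{lem}\label{lem:embedding}
Let $z \in \HH$ and $\delta>0$. The following holds for all sufficiently large $m$.
Let $T \in \cT$ be a torus on which $\Theta$ is a principal polarization, and
$\iota:T \to \PP^N$ an embedding by a complete linear system of class $4\Theta$.
Then
$$
|\phi_z^\pm(F)-\phi_{m^2z/4}^\pm(\iota_*m_T^*F)|<\delta
$$
for all non-zero $F \in \D(T)$.
\end{lem}

\begin{proof}
We set $w:=m^2z/4$.
By Lemma \ref{lem:admissible}, $w$ is admissible for all these embeddings if $m \gg 0$.
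By Lemma \ref{lem:isogeny}, the categories
$\cP^{(m)}(\phi):=\{F \mid \iota_*m_T^*F \in \cP_w(\phi)\}$ form the slicing of a
stability condition on $T$ for which points have phase 1.
We write $\td(\PP^N)^{-1}=u(H)$, where $u(x)=((1-e^{-x})/x)^{N+1}$.
By the Grothendieck-Riemann-Roch theorem, the central charge is $m^{2n}$ times
$$
Z^{(m)}(F):=-\int_Y e^{-z\Theta}u(4\Theta/m^2)\ch(F).
$$
$Z^{(m)}$ is independent of $T$ and converges to $Z_z$.
For $m \gg 0$, the deformation theorem gives a point of $\cS$ with central charge $Z^{(m)}$
whose slicing is within $\delta$ of $\cP_z$, and points have phase 1 for it.
By the uniqueness, this slicing is $\cP^{(m)}$ on every $T$.
\end{proof}

We use the following results of Abramovich and Polishchuk.

\begin{thm}[\cite{AP}]\label{thm:AP}
Let $(Z,\cP)$ be a stability condition on $\PP^N$ with values in $\QQ(\I)$, and assume that
$\tan \pi\chi \in \QQ$.
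Let $S$ be a smooth quasi-projective variety and ${\mathcal E} \in \D(\PP^N \times S)$.
If ${\mathcal E}_o \in \cP((\chi,\chi+1])$ for a point $o \in S$, then
${\mathcal E}_s \in \cP(>\chi)$ for all $s$ in a Zariski neighborhood of $o$.
\end{thm}

Indeed the heart $\cP((\chi,\chi+1])$ is noetherian by \cite[Prop. 5.0.1]{AP}.
By the open heart property \cite[Prop. 3.3.2]{AP}, ${\mathcal E}$ lies in the heart of the
associated constant $t$-structure over a neighborhood of $o$, and the restriction to a
fiber is right $t$-exact.

\begin{prop}\label{prop:pull-back}
Let $E_k \in \cP_{z_k}(\psi_k)$ be finitely many semi-stable objects on $\PP^n$, and let
$\epsilon,M>0$.
Then there are an $M$-general torus $T$ and a finite morphism $\rho:T \to \PP^n$ with
$\rho^*H=2\Theta$ such that
$$
\rho^*E_k \in \cP_{2z_k}((\psi_k-\epsilon,\psi_k+\epsilon))
$$
for all $k$.
\end{prop}

\begin{proof}
Let $p:{\mathcal Y} \to {\mathcal A}$ be the universal family, and ${\mathcal L}$ the pull-back
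of the Poincar\'e bundle by the graph of the polarization. Its class on each fiber is
$2\Theta$.
Let $S$ be the open subset of the vector bundle $(p_*{\mathcal L})^{\oplus(n+1)}$
consisting of tuples of sections without a common zero.
$S$ is smooth and irreducible, and $S \to {\mathcal A}$ is an open map.
We have a morphism $\rho:{\mathcal Y}_S \to \PP^n$ whose restrictions
$\rho_s:T_s \to \PP^n$ to the fibers are finite.
There is $o \in S$ such that $T_o=Y$ and $\rho_o$ is the composite of a translation with $q$.
Thus $\rho_o^*E_k \in \cP_{2z_k}(\psi_k)$.
Replacing $S$ by a neighborhood of $o$, we have an embedding
$\iota:{\mathcal Y}_S \to \PP^N \times S$ defined by ${\mathcal L}^2$.

We call $s \in S$ special, if the polarized abelian variety $T_s$ is isomorphic to
$(T,\Theta)$ with $T \in \cT$. We then identify $T_s$ with any such $T$.
We claim that for $E \in \cP_z(\psi)$ on $\PP^n$, there is a Zariski neighborhood of $o$
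whose special points satisfy $\rho_s^*E \in \cP_{2z}(>\psi-\epsilon)$.

We may assume that $\delta:=\epsilon/3<\frac14$.
We apply Lemma \ref{lem:embedding} to a point of $\QQ(\I)$ close to $2z$.
It gives $m$ and $w \in \QQ(\I) \cap \HH$ such that
$$
|\phi_{2z}^\pm(F)-\phi_w^\pm(\iota_{s*}m_{T_s}^*F)|<\delta
$$
for all special $s$ and all non-zero $F \in \D(T_s)$.
We set ${\mathcal E}:=\iota_*m_{{\mathcal Y}_S}^*\rho^*E$.
Since ${\mathcal Y}_S$ is flat over $S$, we have
${\mathcal E}_s=\iota_{s*}m_{T_s}^*\rho_s^*E$.
Hence ${\mathcal E}_o \in \cP_w((\psi-\delta,\psi+\delta))$.
We take $\chi \in (\psi-2\delta,\psi-\delta)$ with $\tan \pi\chi \in \QQ$.
By Theorem \ref{thm:AP}, ${\mathcal E}_s \in \cP_w(>\chi)$ in a Zariski neighborhood of $o$.
For special $s$ in this neighborhood, we get
$\phi_{2z}^-(\rho_s^*E)>\chi-\delta>\psi-\epsilon$, which proves the claim.

Pull-backs commute with duals. So $E_k^\vee[n] \in \cP_{-\bar{z}_k}(2-\psi_k)$ by
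Lemma \ref{lem:basic} (3), and the claim for $E_k^\vee[n]$ gives
$\rho_s^*E_k \in \cP_{2z_k}(<\psi_k+\epsilon)$.
Thus all the required bounds hold at the special points of a non-empty Zariski open subset
of $S$. We conclude by applying Lemma \ref{lem:general} to its image in ${\mathcal A}$.
\end{proof}

\section{Tensor products}\label{sect:tensor}

\subsection{The main result and its consequences}

Let $\iota:X \hookrightarrow \PP^n$ be a smooth projective variety.

\begin{thm}\label{thm:main}
Let $z_1,\dots,z_m \in \HH$ be admissible for $X$, $z \in \HH$, and
$\phi_1,\dots,\phi_m,\phi \in (0,1)$.
Assume that there are matrices $A_k$ of type $(z_k,\phi_k)$ and $A$ of type $(z,\phi)$ with
$$
A_1+\cdots+A_m \geq A.
$$
Then $\iota_*(E_1 \otimes \cdots \otimes E_m) \in \cP_z(\geq \phi)$ for all objects
$E_k \in \cP_{z_k}(\geq \phi_k)$ on $X$.
In particular, if $z$ is also admissible, then
$$
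\cP_{z_1}(\geq \phi_1) \otimes \cdots \otimes \cP_{z_m}(\geq \phi_m)
\subset \cP_z(\geq \phi)
$$
in $\D(X)$.
\end{thm}

\begin{rem}\label{rem:Horn}
For $m=2$, such matrices exist if and only if
$$
\sum_{k \in K}\lambda_k(z,\phi) \leq
\sum_{i \in I}\lambda_i(z_1,\phi_1)+\sum_{j \in J}\lambda_j(z_2,\phi_2)
$$
for all triples $(I,J,K)$ in Horn's list, including $I=J=K=\{1,\dots,n\}$
(\cite{Fu2}). The answer is the same for real symmetric and for Hermitian
matrices (\cite{Fu1}).
\end{rem}

We postpone the proof to subsection \ref{subsect:proof} and first deduce the results stated in
the introduction.
For $z=b+\I a$ and $\phi \in (0,1)$, we set
$$
\mu(z,\phi):=b-a\cot \pi\phi.
$$
It is the slope $\mu_z$ of a semi-stable object of phase $\phi$, and
$\phi \mapsto \mu(z,\phi)$ is an increasing bijection from $(0,1)$ to $\RR$.

\begin{lem}\label{lem:matrix}
There are a real symmetric matrix $P$ and a vector $v \in \RR^n$ such that
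$$
b+aP+(\mu(z,\phi)-b)\,v\,{}^t\!v
$$
is of type $(z,\phi)$ for all $z=b+\I a$ and $\phi$.
Moreover $\sum_j\lambda_j(z,\phi)=n\mu(z,\phi)$.
\end{lem}

\begin{proof}
We may assume that $z=\I$.
We write $(x+\I)^n=f(x)+\I g(x)$ with real polynomials $f,g$.
Then $g(x)/f(x)=\tan(n\arccot x)$.
Hence for $t:=\mu(\I,\phi)$, the roots of
$$
f-tg=x^n-ntx^{n-1}+\cdots
$$
are the $\lambda_j(\I,\phi)$. This gives the second claim.
The function $g/f$ has $n$ simple real poles $c_j$ and decreases between them. So
$g/f=\sum_j v_j^2/(x-c_j)$ with $v_j \in \RR$.
For the diagonal matrix $P$ with entries $c_j$, we have
$$
\det(x-P-t\,v\,{}^t\!v)=f(x)\Big(1-t\sum_j\frac{v_j^2}{x-c_j}\Big)=f(x)-tg(x).
$$
\end{proof}

\begin{cor}\label{cor:slope}
Assume that $z$, $w$ and $z+w$ are admissible for $X$.
If $E \in \cP_z(>0)$ and $F \in \cP_w(>0)$, then $E \otimes F \in \cP_{z+w}(>0)$ and
$$
\mu_{z+w}^-(E \otimes F) \geq \mu_z^-(E)+\mu_w^-(F).
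$$
\end{cor}

\begin{proof}
We take real numbers $\mu_1 \leq \mu_z^-(E)$ and $\mu_2 \leq \mu_w^-(F)$, and define
$\phi_1,\phi_2,\phi$ by $\mu(z,\phi_1)=\mu_1$, $\mu(w,\phi_2)=\mu_2$ and
$\mu(z+w,\phi)=\mu_1+\mu_2$.
The matrix in Lemma \ref{lem:matrix} is linear in $(b,a,\mu)$.
So the corresponding matrices satisfy $A_1+A_2=A$, and
$E \otimes F \in \cP_{z+w}(\geq \phi)$ by Theorem \ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:vanishing}
Let $z_k$, $\phi_k$, $A_k$ and $E_k$ be as in Theorem \ref{thm:main}.
If $t$ is an integer with $A_1+\cdots+A_m>t$, then
$$
H^i(X,E_1 \otimes \cdots \otimes E_m(-t-n-1))=0,\quad i>0.
$$
\end{cor}

\begin{proof}
We take $z=b+\I a$ with $b$ slightly larger than $t$ and $a$ very small.
Then a matrix $A$ of type $(z,\frac12)$ satisfies $t<A<\sum_k A_k$.
By \eqref{eq:line-bundle}, $\cO_{\PP^n}(t)[n-i]$ has phase less than $\frac12$ for $i>0$.
The claim follows from Theorem \ref{thm:main} and Serre duality on $\PP^n$.
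\end{proof}

\begin{cor}\label{cor:ample}
Let $z$ be admissible for $X$, and let $E \in \cP_z(>0)$ be a vector bundle with
$\mu_z^-(E)>0$.
Then $E^{\otimes n}(-1)$ is globally generated, and $E$ is ample.
\end{cor}

\begin{proof}
We take $\phi \in (0,1)$ with $E \in \cP_z(\geq \phi)$ and $\mu(z,\phi)>0$.
Let $A_1,\dots,A_n$ be the diagonal matrices whose entries are the cyclic permutations of the
$\lambda_j(z,\phi)$. Their sum is the scalar $n\mu(z,\phi)>0$.
By Corollary \ref{cor:vanishing} with $t=i-n$, we have
$H^i(E^{\otimes n}(-1-i))=0$ for $1 \leq i \leq n$.
Hence $E^{\otimes n}(-1)$ is 0-regular and globally generated.
Then $S^nE$ is ample, and so is $E$ (\cite[sect. 6.1]{La}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{subsect:proof}

Let $Q$ be a $\sigma_z$-semi-stable object on $\PP^n$ of phase $\psi<\phi$.
We have to show that
\begin{equation}\label{eq:goal}
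\Hom(\iota_*(E_1 \otimes \cdots \otimes E_m),Q)=0.
\end{equation}

We first assume that $X=\PP^n$.
We may assume that each $E_k$ is semi-stable, of phase $\psi_k \geq \phi_k$.
We decrease $\phi$ slightly, and then decrease the $\phi_k$ by a much smaller amount, keeping
the eigenvectors of the matrices fixed.
Since the $\lambda_j$ are continuous and strictly increasing in the phase, we may assume that
$$
\sum_k A_k>A,\quad \psi_k>\phi_k+2\epsilon,\quad \psi<\phi-2\epsilon
$$
for some $0<\epsilon<\frac18$.
The matrices $2A_k$ and $2A$ are of type $(2z_k,\phi_k)$ and $(2z,\phi)$.
We take neighborhoods $U_k$ of $2A_k$ and $U$ of $2A$ such that \eqref{eq:boundary} holds
for all $W_k \in U_k$ and $W \in U$, and set
$$
R:=2^{n+1}n!\max\{|Z_{z_1}(E_1)|,\dots,|Z_{z_m}(E_m)|,|Z_z(Q)|\}.
$$
Proposition \ref{prop:path} gives $W_k \in U_k \cap \HH_n$, $W \in U \cap \HH_n$ and a number $M$
which works for all of them.

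By Proposition \ref{prop:pull-back}, there are an $M$-general torus $T$ and a finite
morphism $\rho:T \to \PP^n$ with $\rho^*H=2\Theta$ such that the $\sigma_{2z_k}$-phases of
$\rho^*E_k$ are within $\epsilon$ of $\psi_k$, and the $\sigma_{2z}$-phases of $\rho^*Q$ are
within $\epsilon$ of $\psi$.
Since $Z_{2z_k}(\rho^*E_k)=2^nn!Z_{z_k}(E_k)$ and $\epsilon<\frac18$, the central charge of each
Harder-Narasimhan factor of $\rho^*E_k$ has absolute value at most $R$.
The same holds for $\rho^*Q$.
Applying Proposition \ref{prop:path} to these factors, we get
$$
\rho^*E_k \in \cP_{W_k}(\geq \tfrac12),\quad \rho^*Q \in \cP_W(\leq \tfrac12).
$$
Hence $\Hom(\rho^*(E_1 \otimes \cdots \otimes E_m),\rho^*Q)=0$ by
Proposition \ref{prop:boundary}.
Since $\rho$ is finite and flat, the trace map shows that $Q$ is a direct summand of
$\rho_*\rho^*Q$. Therefore \eqref{eq:goal} holds.

We next treat a general $X$.
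For $E \in \cP_{z_k}(\geq \phi_k)$ on $X$, we define $E'$ by the triangle
$$
E' \to \iota^*\iota_*E \to E \to E'[1].
$$
It splits after applying $\iota_*$. So $\iota_*E'$ is a direct summand of
$\iota_*\cO_X \otimes \iota_*E$, and $E' \in \cP_{z_k}(\geq \phi_k)$ by the admissibility
of $z_k$.
We repeat this $d$ times and use $\cP_{z_k}(>0) \subset \D^{\leq 0}$.
It follows that $E_k$ lies in the extension closure of $\D^{\leq -d}(X)$ and objects
$\iota^*G_k[l]$, where $l \geq 0$ and $G_k \in \cP_{z_k}(\geq \phi_k)$ on $\PP^n$.
By the projection formula, $\iota_*(E_1 \otimes \cdots \otimes E_m)$ lies in the extension
closure of $\D^{\leq -d}(\PP^n)$ and objects
$$
G_1 \otimes \cdots \otimes G_{m-1} \otimes \iota_*E_m[l],\quad l \geq 0.
$$
The latter have no non-zero morphism to $Q$ by the first case, and the same is true for
$\D^{\leq -d}(\PP^n)$ if $d \gg 0$. Hence \eqref{eq:goal} holds.
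\qed

\section{Appendix}

\subsection{Resolutions by line bundles}

The following is Mumford's argument on regularity (cf. \cite[sect. 1.8]{La}), applied to complexes.

\begin{lem}\label{lem:resolution}
Let $N$ be a very ample line bundle on an abelian variety $T$ of dimension $n$.
Assume that $G \in \D(T)$ satisfies $H^i(G \otimes N^j)=0$ for all $i>0$ and $j \geq -n$.
Then $G \in \D^{\leq 0}(T)$, and for every $d \geq 1$, $G$ lies in the extension closure of
$\D^{\leq -d}(T)$ and the objects $N^{-l(n+1)}[l]$, $0 \leq l<d$.
\end{lem}

\begin{proof}
For $j \gg 0$, $H^i(G \otimes N^j)$ is the space of sections of the $i$-th cohomology sheaf
of $G \otimes N^j$. Hence $G \in \D^{\leq 0}(T)$.
We take a subspace $U \subset H^0(N)$ of dimension $n+1$ which generates $N$, and tensor the
Koszul complex
$$
0 \to \wedge^{n+1}U \otimes N^{-n} \to \cdots \to \wedge^2U \otimes N^{-1}
\to U \otimes \cO_T \to N \to 0
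$$
with $G \otimes N^j$, $j \geq 0$.
Since $H^i(G \otimes N^{j-i})=0$ for $1 \leq i \leq n$, the map
$U \otimes H^0(G \otimes N^j) \to H^0(G \otimes N^{j+1})$ is surjective.
Therefore $H^0(G) \otimes H^0(N^j) \to H^0(G \otimes N^j)$ is surjective for all $j \geq 0$.

We define $G_1$ by the triangle $G_1 \to H^0(G) \otimes \cO_T \to G \to G_1[1]$.
Since $H^i(N^j)=0$ for $i,j>0$, we get $H^i(G_1 \otimes N^j)=0$ for $i,j>0$.
Thus $G_1 \otimes N^{n+1}$ satisfies the same assumption as $G$, and the claim follows by
induction on $d$.
\end{proof}

\subsection{Examples}

Let $X=\PP^n$, $z=b+\I a$ and $w=b'+\I a'$.
If $(s-b)/a=(t-b')/a'>\cot(\pi/2n)$, then $\cO(s)$, $\cO(t)$ and $\cO(s+t)$ have the same
phase in $(0,1)$ for $\sigma_z$, $\sigma_w$ and $\sigma_{z+w}$ respectively.
So the equality holds in \eqref{eq:intro}.
On the other hand, a tensor product of semi-stable objects need not be semi-stable.
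For a line $\ell \subset \PP^2$, the sheaf $\cO_\ell$ is semi-stable for $a \gg 0$, while
$\cO_\ell \otimes \cO_\ell=\cO_\ell \oplus \cO_\ell(-1)[1]$.

\begin{prop}\label{prop:necessary}
Assume that
$$
\cP_{kz_1}(\geq \phi_1) \otimes \cP_{kz_2}(\geq \phi_2) \subset \cP_{kz}(\geq \phi)
$$
on $\PP^n$ for all positive integers $k$. Then
\begin{equation*}
\begin{split}
\lambda_{i+j-1}(z,\phi) & \leq \lambda_i(z_1,\phi_1)+\lambda_j(z_2,\phi_2)
\quad (i+j-1 \leq n),\\
\mu(z,\phi) & \leq \mu(z_1,\phi_1)+\mu(z_2,\phi_2).
\end{split}
\end{equation*}
In particular, for $n \leq 2$, the assumption holds if and only if there are matrices as in
Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
We note that $\lambda_j$ and $\mu$ are homogeneous in $z$.
We set $s:=\lceil k\lambda_i(z_1,\phi_1) \rceil$ and $t:=\lceil k\lambda_j(z_2,\phi_2) \rceil$.
Applying \eqref{eq:line-bundle} to $\cO(s)[i-1]$, $\cO(t)[j-1]$ and their product, we get
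$s+t \geq k\lambda_{i+j-1}(z,\phi)$. The first inequality follows as $k \to \infty$.

Let $\ell \subset \PP^n$ be a line.
For $k \gg 0$, the parameters $kz_1,kz_2,kz$ are admissible for $\ell$.
By the classification of stability conditions on $\PP^1$ \cite{Ok}, the induced stability is the
slope stability. So $\cO_\ell(t)$ is semi-stable, and its slope is $t-\frac{n-1}{2}$.
We take the least $s,t$ with $\cO_\ell(s) \in \cP_{kz_1}(\geq \phi_1)$ and
$\cO_\ell(t) \in \cP_{kz_2}(\geq \phi_2)$.
There is a non-zero morphism $\cO_\ell(s) \otimes \cO_\ell(t) \to \cO_\ell(s+t)$, so
$s+t-\frac{n-1}{2} \geq k\mu(z,\phi)$. The second inequality follows as $k \to \infty$.

By Lemma \ref{lem:matrix}, the second inequality is that for the traces.
For $n \leq 2$, we have thus obtained all the inequalities of Remark \ref{rem:Horn}.
The converse is Theorem \ref{thm:main}.
\end{proof}

\begin{rem}
The central charge $Z_z$ on $X \subset \PP^n$ contains the inverse Todd class of the normal
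bundle, and \eqref{eq:intro} fails in general without this factor.
Let $X$ be a surface with a smooth rational curve $D$ such that $(D^2)=-c<0$.
We consider the stability conditions of \cite{AB} with central charge
$-\int_X e^{-\I aH}\ch(E)$.
For $a \gg 0$, the sheaf $\cO_D$ is stable (see \cite[sect. 7.2]{Y}), and its slope is
$\mu:=c/2(H,D)$.
Since there is a non-zero morphism $\cO_D \otimes \cO_D \to \cO_D$, the smallest slope of
$\cO_D \otimes \cO_D$ is at most $\mu$, which is less than $2\mu$.
\end{rem}

\end{document}
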